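\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\boldhead}[1]{\bigskip\noindent\textbf{#1}\par\noindent}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\eu}{e}
\DeclareMathOperator{\id}{id}

\title{Euler numbers of smooth circle actions\\ with an exceptional minimal set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Euler numbers of the smooth actions of a genus $g$ surface group on the circle that have an exceptional minimal set. They are exactly the integers $e$ with $|e|\le 2g-3$, so the strict Milnor--Wood inequality proved by Ghys in 1987 is sharp in every genus. More precisely, every foliated cobordism class with Euler number in this range contains a faithful genus $g$ action with an exceptional minimal set. We deduce the minimal genus of every class in $H_2(\Diff^\infty_+(S^1);\Z)$ with non-zero Euler number, and we find the exact Milnor--Wood inequality for Thompson's group $T$.

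The main tool is a pair of homeomorphisms that traverse the same intervals in opposite orders. Such a pair lets us correct errors in a surface relation without adding a handle.
\end{abstract}

\section{Introduction}

Fix $g\ge 2$, and write $\Gamma_g$ for the fundamental group of the closed oriented surface $\Sigma_g$. An orientation preserving action $\rho$ of $\Gamma_g$ on the circle is the holonomy of a foliated circle bundle over $\Sigma_g$. The topology of this bundle is measured by the Euler number $\eu(\rho)$, which satisfies the Milnor--Wood inequality $|\eu(\rho)|\le 2g-2$ \cite{Milnor,Wood}. The dynamics is of one of three types: there is a finite orbit, or every orbit is dense, or there is an invariant Cantor set contained in the closure of every orbit. Such a Cantor set is called an \emph{exceptional minimal set}.

How does the type constrain the Euler number? A finite orbit forces $\eu(\rho)=0$, while M\"obius actions with dense orbits realize every value that the inequality allows. This paper settles the third case.

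\boldhead{Known results}
For homeomorphisms there is no constraint, since one can blow up an orbit as Denjoy did. For diffeomorphisms, Ghys found that there is one.

\begin{theorem}[Ghys \cite{Ghys87}]\label{ghys}
Let $\rho:\Gamma_g\to\Diff^r_+(S^1)$ have an exceptional minimal set.
\begin{enumerate}[a)]
\item If $r\ge2$, then $|\eu(\rho)|\le 2g-3$.
\item If $\rho$ is real analytic, then $\eu(\rho)=0$.
\end{enumerate}
\end{theorem}

Part b) fails in class $C^\infty$. The first counterexamples come from the smooth actions of Thompson's group $T$ discovered by Ghys and Sergiescu \cite{Ghys87,GS}, and further examples with non-zero Euler number were given by Minakawa \cite{Minakawa}. The computation of stable commutator length in the lift of $T$ \cite[Chapter 5]{Calegari} implies that the ratio $|\eu(\rho)|/(2g-2)$ can approach $1$ as the genus varies. To our knowledge, the problem of finding the optimal inequality for a given genus has remained open. We solve it.

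\begin{theorem}[\textbf{Sharp inequality}]\label{sharp}
Let $g\ge2$ and $2\le r\le\infty$. There is a $C^r$ action of $\Gamma_g$ on the circle with an exceptional minimal set and Euler number $e$ if and only if $|e|\le 2g-3$.
\end{theorem}

\boldhead{Cobordism classes}
Let $G=\Diff^\infty_+(S^1)$, regarded as a discrete group. An action $\rho:\Gamma_g\to G$ has a class $[\rho]\in H_2(G;\Z)$, the cobordism class of its foliated bundle. This is a much finer invariant than the Euler number. Thurston showed that the Euler and Godbillon--Vey numbers together map $H_2(G;\Z)$ onto $\Z\oplus\R$ \cite{Thurston72,Thurston74}, and no full description of this group is needed below. Our main theorem says that the bound of Theorem \ref{ghys} is the only obstruction in each class, even if we ask for a faithful action.

\begin{theorem}[\textbf{Realization}]\label{main}
Let $g\ge2$, and let $x\in H_2(G;\Z)$ have Euler number $e$ with $|e|\le 2g-3$. Then $x=[\rho]$ for a faithful action $\rho:\Gamma_g\to G$ with an exceptional minimal set.
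\end{theorem}

In particular, for each such $e$ every real number occurs as a Godbillon--Vey number in genus $g$. The situation at $|e|=2g-2$ is the opposite: by another theorem of Ghys \cite{Ghys93}, a smooth action with this Euler number is smoothly conjugate to a Fuchsian one, meaning a discrete faithful representation in $\PSL(2,\R)$. Together these results solve the minimal genus problem when $e\neq0$.

\begin{corollary}[\textbf{Minimal genus}]\label{genus}
Let $x\in H_2(G;\Z)$ have Euler number $e\ne0$. The least genus of a closed connected surface representing $x$ is $|e|/2+1$ if $x$ is the class of a Fuchsian action, and $\lfloor |e|/2\rfloor+2$ otherwise.
\end{corollary}

The examples are built from actions through Thompson's group, for which we prove the following.

\begin{theorem}[\textbf{Milnor--Wood inequality for $T$}]\label{thompson}
For $g\ge 2$, there is a homomorphism $\Gamma_g\to T$ with Euler number $e$ if and only if $|e|\le 2g-3$.
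\end{theorem}

\boldhead{Outline}
Section \ref{background} recalls the Euler number, the group $T$ and its smoothing. In Section \ref{strategy} we use $g-1$ handles to produce all of the Euler number. This leaves one specific element that must be a single commutator, and we introduce the algebraic device that will show this.

The commutator is constructed in Section \ref{commutator}, which completes the proofs of Theorems \ref{sharp} and \ref{thompson}. A reader interested only in Euler numbers may stop there. Sections \ref{faithful} and \ref{classes} modify the action inside the gaps of the Cantor set, first to make it faithful and then to prescribe its class. Section \ref{questions} poses two questions.

\section{Background}\label{background}

\subsection{The Euler number and the class of an action}

We write $S^1=\R/\Z$, $z(x)=x+1$ and $[a,b]=aba^{-1}b^{-1}$. All homeomorphisms preserve orientation. For a group $H$ of circle homeomorphisms, $\tilde H$ is the group of lifts of its elements to $\R$. Fix the presentation
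$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle.$$
The Euler number of $\rho$ is defined by
$$\prod_{i=1}^g[\widetilde{\rho(a_i)},\widetilde{\rho(b_i)}]=z^{\eu(\rho)},$$
for any choice of lifts. It follows from this formula that $\eu(\rho')=\eu(\rho)$ whenever $h\rho'=\rho h$ for a monotone degree one map $h$. See \cite{Ghys01} for these facts and for the three types of dynamics.

By an \emph{arc} we mean a non-empty open interval that is not dense in the circle. For an arc $V$, let $G_V\subset G$ be the subgroup of elements with compact support in $V$. The groups $G_V$ and $G$ are perfect \cite{Thurston74}. So $G$ has a universal central extension
$$0\to H_2(G;\Z)\to\hat G\to G\to 1,$$
and $[\rho]$ is the product of commutators above, with lifts now taken in $\hat G$. There is a unique homomorphism $\pi:\hat G\to\tilde G$ over $G$, and $\pi(x)=z^{\eu(x)}$ for $x\in H_2(G;\Z)$. Precomposing $\rho$ with an orientation reversing automorphism of $\Gamma_g$ changes the signs of $[\rho]$ and $\eu(\rho)$. It is therefore enough to prove our existence statements for $e\ge0$.

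\subsection{Thompson's group}

Call a homeomorphism between intervals or circles \emph{dyadic} if it has a locally finite set of breakpoints, all dyadic rationals, and its pieces have the form $x\mapsto 2^nx+r$ with $n\in\Z$ and $r\in\Z[1/2]$. Thompson's group $T$ consists of the dyadic homeomorphisms of $\R/\Z$. For an arc $V$ with dyadic endpoints, $T_V$ is the subgroup of elements with compact support in $V$.

We use two facts from \cite{CFP}. Any two compact intervals with dyadic endpoints are related by a dyadic homeomorphism, and each $T_V$ is perfect. By the first fact, for each integer $m\geq 1$ the dyadic homeomorphisms of $\R/m\Z$ form a conjugate copy of $T$.

\subsection{Smoothing}

We need the following form of the construction of Ghys and Sergiescu \cite{GS}.

\begin{proposition}\label{smoothing}
There are a homomorphism $\Phi:T\to G$, a continuous monotone degree one map $h:S^1\to S^1$, a number $\delta>0$, and smooth embeddings $\psi_r:(-\delta,\delta)\to S^1$ indexed by the dyadic points $r\in S^1$, such that for all $f\in T$
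$$h\,\Phi(f)=f\,h,\qquad h\,\psi_r\equiv r,\qquad \Phi(f)\,\psi_r=\psi_{f(r)}.$$
\end{proposition}

\begin{proof}
Choose a smooth diffeomorphism $\varphi$ of $\R$ with $\varphi(x+1)=\varphi(x)+2$ that is the identity on some interval $[-\delta,\delta]$. The maps $x\mapsto 2^nx+r$ form the group $\langle t,d\mid dtd^{-1}=t^2\rangle$, where $t(x)=x+1$ and $d(x)=2x$. Hence $t\mapsto z$, $d\mapsto\varphi$ defines a smooth action $\Psi$ of this group. The uniform limit $h=\lim 2^{-n}\varphi^n$ is continuous and nondecreasing, vanishes on $[-\delta,\delta]$, and satisfies $h\Psi(\alpha)=\alpha h$ for every $\alpha$ in the group.

Let $\psi_r$ be the restriction of $\Psi(x\mapsto x+r)$ to $(-\delta,\delta)$. Then $h\psi_r\equiv r$. Since $\varphi$ is the identity on $(-\delta,\delta)$, we also have $\Psi(\alpha)\psi_r=\psi_{\alpha(r)}$. Given $f\in\tilde T$ that equals $\alpha$ on a dyadic interval $[r,s]$, put $\Phi(f)=\Psi(\alpha)$ on $[\psi_r(0),\psi_s(0)]$. The formulas on the two sides of a breakpoint $r$ agree on the image of $\psi_r$, so $\Phi(f)$ is a smooth diffeomorphism. The map $\Phi$ is a homomorphism with $\Phi(z)=z$, and everything descends to the circle.
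\end{proof}

Let $U$ be the union of the images of the $\psi_r$. It is open and non-empty. It is not the whole circle, because $h(U)$ is countable.

\begin{lemma}\label{exceptional}
Let $\rho:\Gamma_g\to T$ have no finite orbit. If an action $\rho'$ preserves $U$ and satisfies $h\rho'=\rho h$, then $\rho'$ has an exceptional minimal set and $\eu(\rho')=\eu(\rho)$.
\end{lemma}

\begin{proof}
A finite orbit of $\rho'$ would project to one of $\rho$. The orbits in $S^1\setminus U$ are not dense. Only the third type of dynamics remains.
\end{proof}

\section{Proof strategy}\label{strategy}

\subsection{Reduction to a single commutator}

Define $\lambda,\mu\in\tilde T$ as follows. Let $\lambda(x)=x+\frac12$, and let $\mu$ map each of the intervals
$$[0,\tfrac12],\quad[\tfrac12,\tfrac34],\quad[\tfrac34,1],\quad[1,\tfrac32]$$
affinely onto the next. Then $\lambda^2=\mu^3=z$; these elements generate a lift of the modular group. Put $u=\mu^{-1}\lambda$. Explicitly,
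$$u(x)=2x\ \text{ on }[0,\tfrac14],\qquad u(x)=x+\tfrac14\ \text{ on }[\tfrac14,\tfrac12],\qquad u(x)=\tfrac{x+1}2\ \text{ on }[\tfrac12,1].$$
So $u$ fixes the integers and moves every other point to the right.

\begin{lemma}\label{extremal}
For $e\ge1$, the element $z^eu^{-6e}$ is a product of $\lfloor e/2\rfloor+1$ commutators in $\tilde T$.
\end{lemma}

\begin{proof}
Let $A=\lambda\mu\lambda^{-1}\mu^{-1}$ and $B=\mu^{-1}\lambda\mu\lambda^{-1}$. Then
$$[A,B]=(\lambda\mu)(\lambda^{-1}\mu^{-2})(\lambda\mu)(\lambda^{-1}\mu)(\lambda\mu^{-2})(\lambda^{-1}\mu).$$
Substituting $\lambda=z\lambda^{-1}$ three times and $\mu^{-2}=z^{-1}\mu$ twice gives $[A,B]=z(\lambda^{-1}\mu)^6=zu^{-6}$. By a theorem of Culler \cite{Culler}, the $e$th power of a commutator is a product of $\lfloor e/2\rfloor+1$ commutators.
\end{proof}

When $e=2g-3$ this uses $g-1$ commutators, and their product has translation number $2g-3$, the largest possible \cite{EHN}. One handle remains, and with it we must produce $u^{6e}$.

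In $\PSL(2,\R)$ this would be easy, since a parabolic element is the commutator of two affine maps. That solution has no analog in $T$. A commutator of two elements with a common fixed point has slope $1$ there, whereas $u$ has one-sided slopes $2$ and $\frac12$ at its only fixed point on the circle.

Instead, as in \cite{EHN}, we write $f=[a,b]$ as the statement that $b$ and $b'=fb$ are conjugate. Giving each of them an attracting and a repelling fixed point pins down their translation numbers and makes them topologically conjugate. Conjugacy in $T$ requires much more, namely that their Mather invariants agree (see \cite{Matucci}). Any change to $b$ also changes $b'$, so we need a way to control the two invariants separately.

\subsection{Reversing a product}

Suppose that $b$ and $b'$ pass through the same intervals in opposite orders. If we insert $h_i$ in the $i$th interval, one map is altered by $h_1\cdots h_k$ and the other by $h_k\cdots h_1$. In a perfect group these two products can be prescribed independently. This is a version of the familiar fact that a leaf of positive genus can absorb holonomy, as in \cite{Gabai}.

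\begin{lemma}\label{reverse}
If $y=[p_1,q_1]\cdots[p_n,q_n]$, there are $h_1,\dots,h_{3n}$, each in one of the groups $\langle p_j,q_j\rangle$, with
$$h_1\cdots h_{3n}=1\qquad\text{and}\qquad h_{3n}\cdots h_1=y.$$
\end{lemma}

\begin{proof}
List the triples $(q_j^{-1},\,p_j^{-1},\,p_jq_j)$ for $j=n,n-1,\dots,1$.
\end{proof}

The next two lemmas are the displacement trick, as used by Burago, Ivanov and Polterovich \cite{BIP}. We include the proofs because we will apply them in $\hat G$.

\begin{lemma}\label{slide}
Let $\iota_1,\dots,\iota_k:H\to K$ be homomorphisms with pairwise commuting images, and let $t\in K$ satisfy $t\,\iota_i(\cdot)\,t^{-1}=\iota_{i+1}$ for $i<k$. If $w=\prod_i\iota_i(h_i)$, then there is $c\in\prod_i\iota_i(H)$ with
$$c^{-1}(tw)c=t\,\iota_k(h_k\cdots h_1).$$
\end{lemma}

\begin{proof}
Put $c_1=c_{k+1}=1$ and $c_i=h_{i-1}\cdots h_1$ for $2\le i\le k$, and let $c=\prod_i\iota_i(c_i)$. Then $c^{-1}twc=t\prod_i\iota_i(c_{i+1}^{-1}h_ic_i)$, and every factor with $i<k$ is trivial.
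\end{proof}

\begin{lemma}\label{two}
Let $H\subset K$ and $t\in K$, and suppose that the subgroups $t^iHt^{-i}$, $i\in\Z$, pairwise commute. Then each element of $[H,H]$ is a product of two commutators in $K$.
\end{lemma}

\begin{proof}
Write the element as $y=h_k\cdots h_1$ with each $h_i$ a commutator in $H$. Apply Lemma \ref{slide} with $\iota_i$ equal to conjugation by $t^{i-k}$. Then $w$ is a single commutator, and $y=[t^{-1},c^{-1}]\,c^{-1}wc$.
\end{proof}

\begin{corollary}\label{fourteen}
For any $X,Y\in T$ there are $h_1,\dots,h_{14}\in T$, each supported in some arc, with $h_1\cdots h_{14}=X$ and $h_{14}\cdots h_1=Y$.
\end{corollary}

\begin{proof}
Every $X\in T$ is a product $x_1x_2$ of two elements supported in arcs. Indeed, take a dyadic interval $J$ so small that $J\cup X(J)$ lies in an arc $V$, and take $x_1\in T_V$ agreeing with $X$ on $J$.

Every element of $T_V$ is a product of two commutators in $T_V$. To see this, note that it lies in the perfect group $T_{V'}$ for some arc $V'$ with closure in $V$. Some $t\in T_V$ makes the arcs $t^i(V')$ pairwise disjoint, and Lemma \ref{two} applies.

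So $Y(x_2x_1)^{-1}$ is a product of four commutators, each formed in some $T_V$. Take $h_1=x_1$ and $h_2=x_2$, followed by the twelve elements given by Lemma \ref{reverse}.
\end{proof}

\section{Proofs of Theorems \ref{sharp} and \ref{thompson}}\label{commutator}

\begin{definition}
A \emph{ladder} for $(a,b)$ is a sequence of six distinct points $x_1,\dots,x_6$ with $aba^{-1}(x_i)=x_{i+1}$ and $b(x_{i+1})=x_i$ for $1\le i\le5$.
\end{definition}

Ladders are only needed for Theorem \ref{main}, but the construction provides them at no extra cost.

\begin{proposition}\label{key}
For each $m\ge1$ there are $a,b\in T$ such that
\begin{enumerate}[i)]
\item $[\tilde a,\tilde b]=u^{2m}$;
\item $\langle a,b\rangle$ has no finite orbit;
\item there is a finite set $Q\subset\langle a,b\rangle$ such that each point of $S^1$ is sent by some element of $Q$ to the first point of a ladder.
\end{enumerate}
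\end{proposition}

\begin{proof}
The affine map $[0,1]\to[\frac14,\frac12]$ extends to a dyadic homeomorphism $\R\to(0,1)$ that conjugates $y\mapsto y+1$ to $u$. We use it to identify the circle with $\R\cup\{\infty\}$. Let $\tau(y)=y+m$. The element $f\in T$ covered by $u^{2m}$ is then $\tau^2$.

\boldhead{Step 1: a topological solution}
Define $b_0$ by specifying its displacement. It takes the following values, is affine between them, and is constant on the two unbounded intervals.
$$\begin{array}{c|ccccc}
y & -2m & 2m & 42m & 46m & 50m\\ \hline
b_0(y)-y & m & -m & -m & -3m & m
\end{array}$$
The slopes of $b_0$ on the four bounded intervals are $\frac12,1,\frac12,2$, and $b_0=u^m$ near $\infty$. So $b_0\in T$. Let $O$ be the closed interval from $50m$ through $\infty$ to $-2m$. Choose $v\in T$, supported in $O$, that moves no point backwards along $O$ and does not fix $\infty$. Put
$$b_*=b_0v,\qquad b_*'=fb_* .$$

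Both maps move every point of $O$ strictly forward, and they send its terminal point $-2m$ to $-m$ and to $m$ respectively. Hence neither has a fixed point in $O$. From the table, the fixed points of $b_*$ are $p=0$ and $q=49m$, and those of $b'_*$ are $p'=44m$ and $q'=47m$. The slope is $\frac12$ near $p$ and $p'$, and $2$ near $q$ and $q'$. Thus the translations $\alpha_p$ and $\alpha_q$ taking $p$ to $p'$ and $q$ to $q'$ conjugate $b_*$ to $b_*'$ near $p$ and $q$.

Let $I=(p,q)$ and $I'=(p',q')$. Let $J$ be the open interval from $q$ through $\infty$ to $p$, and $J'$ the one from $q'$ through $\infty$ to $p'$. The interval $Z=[2m,42m]$ lies in $I\cap J'$, is disjoint from $I'\cup J$, and satisfies
\begin{equation}\label{zone}
b_*=\tau^{-1}\quad\text{and}\quad b'_*=\tau\quad\text{on }Z.
\end{equation}

\boldhead{Step 2: the obstructions}
By iteration, $\alpha_p$ and $\alpha_q$ extend to dyadic homeomorphisms $\beta_p,\beta_q:I\to I'$, each conjugating $b_*$ to $b_*'$. Likewise $\alpha_p^{-1}$ and $\alpha_q^{-1}$ extend to dyadic homeomorphisms $\gamma_p,\gamma_q:J'\to J$, each conjugating $b_*'$ to $b_*$. By \eqref{zone}, the identity map of $Z$ extends to dyadic homeomorphisms $\theta:I\to\R$ and $\theta':J'\to\R$ with
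$$\theta b_*\theta^{-1}=\tau^{-1},\qquad\theta'b'_*\theta'^{-1}=\tau.$$
The maps
$$\tilde X=\theta\beta_p^{-1}\beta_q\theta^{-1},\qquad\tilde Y=\theta'\gamma_p^{-1}\gamma_q\theta'^{-1}$$
commute with $\tau$, so they induce dyadic homeomorphisms $X$ and $Y$ of $\R/m\Z$. Corollary \ref{fourteen} gives dyadic homeomorphisms $h_1,\dots,h_{14}$ of $\R/m\Z$, each supported in an arc, with
$$h_1\cdots h_{14}=X,\qquad h_{14}\cdots h_1=Y.$$

\boldhead{Step 3: the correction}
Lift the arc supporting $h_i$ to a subinterval of $(2mi,\,2m(i+1))$. Let $w_i$ be the copy of $h_i$ on this subinterval, extended by the identity. Then $w=w_1\cdots w_{14}$ is supported in $[2m,30m]\subset Z$. Set
$$b=b_*w,\qquad b'=fb=b_*'w.$$
We show that $b$ and $b'$ are conjugate in $T$.

Let $w_i^{\pm}=\prod_{j\ge1}\tau^{\pm j}w_i\tau^{\mp j}$, a locally finite product of maps of $\R$ with disjoint supports. Then $w_i^\pm\tau^{\pm1}(w_i^\pm)^{-1}=\tau^{\pm1}w_i$. Moreover $w_i^+$ commutes with $w_l$ for $l<i$, and $w_i^-$ commutes with $w_l$ for $l>i$. Therefore $c_+=w_{14}^+\cdots w_1^+$ and $c_-=w_1^-\cdots w_{14}^-$ satisfy
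$$c_+\tau c_+^{-1}=\tau w,\qquad c_-\tau^{-1}c_-^{-1}=\tau^{-1}w.$$
The map $c_-$ is the identity near $+\infty$ and agrees with a lift of $X$ near $-\infty$. The map $c_+$ is the identity near $-\infty$ and agrees with a lift of $Y$ near $+\infty$.

Since $\theta$ is the identity on $Z$, we have $\theta b\theta^{-1}=\tau^{-1}w$. Since $w$ is trivial on $I'$, we have $b'=b_*'$ there. Hence
$$\beta=\beta_q\,\theta^{-1}c_-^{-1}\theta:I\to I'$$
is a dyadic conjugacy from $b$ to $b'$. Near $q$ it equals $\alpha_q$. Near $p$ it equals
$$\beta_p\,\theta^{-1}\tilde Xc_-^{-1}\theta=\beta_p\,\theta^{-1}\tau^{j}\theta=\alpha_p\,b_*^{-j}$$
for some $j\in\Z$. So $\beta$ is affine near both endpoints and has finitely many breakpoints.

In the same way, $\gamma=\gamma_q\,\theta'^{-1}c_+^{-1}\theta':J'\to J$ is a dyadic conjugacy from $b'$ to $b$ that is affine near both endpoints. The maps $\beta$ and $\gamma^{-1}$ fit together to give $a\in T$ with $aba^{-1}=fb$.

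\boldhead{Step 4: lifts and ladders}
Let $\tilde b$ be the lift of $b$ that fixes the lifts of $p$. On lifts of $[-2m,50m]$ it is given by the formula for $b$ in our coordinate, as is $u^{2m}$ by the formula for $f$. So $u^{2m}\tilde b$ fixes the lifts of $p'$. Thus $u^{2m}\tilde b$ and $\tilde a\tilde b\tilde a^{-1}$ are lifts of $fb$ with translation number zero, and they must be equal. This proves i).

Since $b$ moves $\infty$, every orbit of $\langle a,b\rangle$ contains a point of $\R$. The $f$-orbit of such a point is infinite, which proves ii). It also meets the open interval $(30m,33m)$. By compactness, a finite set $Q$ suffices to bring every point of the circle into this interval. Finally, $b=\tau^{-1}$ and $b'=\tau$ on $[30m,42m]$, so $y,y+m,\dots,y+5m$ is a ladder for every $y\in(30m,33m)$.
\end{proof}

\begin{corollary}\label{model}
Let $g\ge2$ and $0\le e\le2g-3$. There is $\rho_0:\Gamma_g\to T$ with Euler number $e$ such that $(\rho_0(a_g),\rho_0(b_g))$ is a pair given by Proposition \ref{key}.
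\end{corollary}

\begin{proof}
If $e\ge1$, then $\lfloor e/2\rfloor+1\le g-1$. By Lemma \ref{extremal}, $z^eu^{-6e}$ is a product of $g-1$ commutators, some of which may be trivial. Complete the relation with Proposition \ref{key} for $m=3e$. If $e=0$, take the pair $(a,b)$ for $m=1$. Send $(a_1,b_1)$ to $(b,a)$, send $(a_g,b_g)$ to $(a,b)$, and send the other generators to the identity.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{sharp} and \ref{thompson}]
Corollary \ref{model} gives the existence statement in Theorem \ref{thompson}. By Lemma \ref{exceptional}, $\Phi\rho_0$ is a $C^\infty$ action with an exceptional minimal set and Euler number $e$. With Theorem \ref{ghys}, this proves Theorem \ref{sharp}.

Conversely, if $\rho:\Gamma_g\to T$ has non-zero Euler number, then it has no finite orbit. So $\Phi\rho$ has an exceptional minimal set, and Theorem \ref{ghys} gives $|\eu(\rho)|\le2g-3$, as observed by Ghys and Sergiescu.
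\end{proof}

\section{Making the action faithful}\label{faithful}

Fix $\rho_0$ as in Corollary \ref{model}. We will use the right halves of the intervals $\psi_r(-\delta,\delta)$ now and save the left halves for the next section. Let $U_+$ and $U_-$ be the unions over $r$ of $\psi_r(0,\delta)$ and $\psi_r(-\delta,0)$.

\begin{proposition}\label{inject}
There is an action $\rho_1:\Gamma_g\to G$ that agrees with $\Phi\rho_0$ outside $U_+$, satisfies $h\rho_1=\rho_0h$, and has the following property: each non-trivial element of $\ker\rho_0$ moves a point of $U_+$.
\end{proposition}

Let $\Omega$ be the $\rho_0$-orbit of a dyadic point, and let $L\to\Sigma_g$ be the connected cover with monodromy $\Omega$. It is non-compact. Lift to $L$ the standard cell structure of $\Sigma_g$. The vertex set is $\Omega$, and for each generator $s$ and each $r\in\Omega$ there is an edge $(s,r)$ from $r$ to $\rho_0(s)r$.

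\begin{lemma}\label{ends}
If $S\subset L$ is a compact subsurface, then each unbounded component of $L\setminus S$ has positive genus.
\end{lemma}

\begin{proof}
Cutting the last handle of $\Sigma_g$ along $b_g$ gives a pair of pants. Its boundary curves represent $b_g$, $b_g'=a_gb_ga_g^{-1}$ and $b_g'b_g^{-1}$. The product $b_gb'_g$ is therefore represented by a figure eight, whose one transverse double point we take as the base point.

Let $x_1,\dots,x_6$ be a ladder in $\Omega$. The figure eight has an embedded closed lift through $x_1$ and $x_2$, and another through $x_2$ and $x_3$. These meet only at $x_2$, where they cross. A neighborhood of their union is a one-holed torus. By Proposition \ref{key} iii), every point of $L$ is within a bounded distance of such a pair of curves, and the curves have bounded length. An unbounded component of $L\setminus S$ has points arbitrarily far from $S$, so it contains such a pair.
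\end{proof}

\begin{lemma}\label{cocycle}
Let $\ell$ be an edge loop in $L$ that is not null-homotopic. The oriented edges of $L$ can be labeled by elements of a finitely generated free group $F$ so that only finitely many labels are non-trivial, the product around each $2$-cell is trivial, and the product along $\ell$ is not.
\end{lemma}

\begin{proof}
Take a compact connected subsurface $S_0$ containing $\ell$ whose complementary components are all unbounded. By Lemma \ref{ends}, we can enlarge it to a compact subsurface $S_1$ that meets each of these components in a connected surface of positive genus. Cap off $\partial S_1$ with discs to get a closed surface $\bar S_1$. No component of $\bar S_1\setminus S_0$ is a disc, so $\pi_1S_0$ injects into $\pi_1\bar S_1$.

Closed orientable surface groups are residually free \cite{Baumslag}. Hence some homomorphism $\pi_1S_1\to F$ kills every boundary curve but not $\ell$. Realize it by a map to a wedge of circles that sends $\partial S_1$ and the vertices in $S_1$ to the base point. Extend this map to $L$ by a constant, and label each edge by its image.
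\end{proof}

\begin{proof}[Proof of Proposition \ref{inject}]
Enumerate the non-trivial elements $\gamma_1,\gamma_2,\dots$ of $\ker\rho_0$, and choose pairwise disjoint open intervals $W_n\subset(0,\delta)$. The element $\gamma_n$ lifts to an essential loop in $L$. Let $\kappa_n$ be the labeling given by Lemma \ref{cocycle}, with values in $F_n$, and let $\omega_n\ne1$ be the product along this loop.

There are homomorphisms $\sigma_n:F_n\to\Diff^\infty_c(W_n)$ with $\sigma_n(\omega_n)\ne\id$ that send the generators arbitrarily $C^\infty$-close to the identity. To obtain one, take M\"obius maps near the identity that freely generate a free group, and cut them off outside a fixed subinterval of $W_n$. If they are close enough to the identity, then $\sigma_n(\omega_n)$ agrees with a non-trivial M\"obius map near the middle of that subinterval.

For each generator $s$ and each $r\in\Omega$, define
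$$\rho_1(s)\,\psi_r=\psi_{\rho_0(s)r}\ \sigma_n(\kappa_n(s,r))\quad\text{on }W_n,$$
and put $\rho_1(s)=\Phi\rho_0(s)$ elsewhere. For a fixed $n$ this alters $\Phi\rho_0(s)$ on finitely many intervals, by precomposition with a smooth diffeomorphism $k_{s,n}$. Choose $\sigma_n$ so small that $\|k_{s,n}-\id\|_{C^n}<2^{-n-1}$ for every $s$. The $k_{s,n}$ have disjoint supports, so their product over $n$ converges to a smooth diffeomorphism. Thus $\rho_1(s)\in G$.

The surface relation holds on $\bigcup_{r\in\Omega}\psi_r(W_n)$ because the labels have trivial product around each $2$-cell. It holds at all other points because it holds for $\Phi\rho_0$. The changes take place inside fibers of $h$, so $h\rho_1=\rho_0h$. Finally, $\rho_1(\gamma_n)$ acts on one of the intervals $\psi_r(W_n)$ by a conjugate of $\sigma_n(\omega_n)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{classes}

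\subsection{Classes with Euler number zero}

For an arc $V$, let $P_V\subset\hat G$ be the preimage of $G_V$, and let $D_V=[P_V,P_V]$. As $G_V$ is perfect, $D_V$ maps onto $G_V$ and is itself perfect. Clearly $D_V\subset D_W$ when $V\subset W$, and $kD_Vk^{-1}=D_{k(V)}$ for $k\in\hat G$. In addition,
\begin{equation}\label{centralize}
\text{if $k\in\hat G$ acts trivially on $V$, then $k$ centralizes $D_V$.}
\end{equation}
This is because $d\mapsto[k,d]$ is a homomorphism from a perfect group to the abelian group $H_2(G;\Z)$.

The central subgroup $N=D_V\cap H_2(G;\Z)$ does not depend on $V$, since $G$ is transitive on arcs. The first assertion below is a known consequence of the theorems of Mather and Thurston \cite{Mather,Thurston74}; compare also \cite{Henriques}. We give a direct proof.

\begin{lemma}\label{kernel}
Every class $\xi\in H_2(G;\Z)$ with Euler number zero lies in $N$. For any arc $V$, it is a product of two commutators in $D_V$.
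\end{lemma}

\begin{proof}
Let $E=\hat G/N$. Inverting the isomorphism $D_V/N\to G_V$ gives homomorphisms $s_V:G_V\to E$. They are compatible with inclusions of arcs and with conjugation. Cover the circle by two arcs $V_1$ and $V_2$. The group $G_{V_1}\cap G_{V_2}$ is the product of the groups of the two components of $V_1\cap V_2$, so $s_{V_1}$ and $s_{V_2}$ agree on it. Hence
$$s(f_1f_2)=s_{V_1}(f_1)\,s_{V_2}(f_2),\qquad f_i\in G_{V_i},$$
is a well defined map on the set $G_{V_1}G_{V_2}$.

Choose arcs $V_i'$, with closures in $V_i$, that still cover the circle. Every $f$ close to the identity factors as $f_1f_2$ with $f_i\in G_{V'_i}$ and $f_2(V_1')\subset V_1$. If $k=k_1k_2$ is another such element, then $f_2k_1f_2^{-1}\in G_{V_1}$, and
$$s(f)s(k)=s_{V_1}(f_1\cdot f_2k_1f_2^{-1})\,s_{V_2}(f_2k_2)=s(fk).$$
So $s$ is a local homomorphism. With the $C^\infty$ topology, $\tilde G$ is a convex set of maps, and in particular is simply connected and locally connected. By the monodromy principle, $s$ extends to a homomorphism $S:\tilde G\to E$ over $G$.

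The quotient map $\hat G\to E$ and the composition $S\pi$ are both homomorphisms over $G$. They are equal because $\hat G$ is perfect. If $\xi$ has Euler number zero, then $\pi(\xi)=1$, and so $\xi\in N$.

Now take an arc $V'$ with closure in $V$, and $t\in D_V$ such that the arcs $t^i(V')$ are pairwise disjoint. The groups $t^iD_{V'}t^{-i}$ commute by \eqref{centralize}, and $\xi\in D_{V'}=[D_{V'},D_{V'}]$. Lemma \ref{two} finishes the proof.
\end{proof}

\subsection{Correcting the class}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $e\ge0$. Take $\rho_0$ from Corollary \ref{model} and $\rho_1$ from Proposition \ref{inject}. By Lemma \ref{exceptional}, $\xi=[\rho_1]-x$ has Euler number zero. We write $H_2(G;\Z)$ multiplicatively when it appears inside $\hat G$.

Let $a,b\in\hat G$ be lifts of $\rho_1(a_g)$ and $\rho_1(b_g)$, and put $b'=aba^{-1}$. Choose a ladder $x_1,\dots,x_6$ of dyadic points for $(\rho_0(a_g),\rho_0(b_g))$, and let $V_i=\psi_{x_i}(-\delta,0)$. On $U_-$ the action $\rho_1$ agrees with $\Phi\rho_0$. So for $i\le5$, Proposition \ref{smoothing} shows that $b'$ maps $V_i$ to $V_{i+1}$ and that $bb'$ acts trivially on $V_i$.

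Let $\iota_i:D_{V_1}\to D_{V_i}$ be conjugation by $b'^{\,i-1}$. By \eqref{centralize}, the images of the $\iota_i$ pairwise commute, and
$$b'\,\iota_i(\cdot)\,b'^{-1}=\iota_{i+1},\qquad b\,\iota_{i+1}(\cdot)\,b^{-1}=\iota_i .$$
Lemmas \ref{kernel} and \ref{reverse} give $h_1,\dots,h_6\in D_{V_1}$ with $h_1\cdots h_6=1$ and $h_6\cdots h_1=\xi$. Let $w=\prod_i\iota_i(h_i)$. Apply Lemma \ref{slide} to $b'$, and then to $b$ with the indices reversed. As $\xi$ is central, we obtain $c,c'\in\prod_iD_{V_i}$ with
$$bw=c\,b\,c^{-1},\qquad b'w=\xi\,c'\,b'\,c'^{-1}.$$
Put $\bar a=c'ac^{-1}$ and $\bar b=bw$. Then
$$\bar a\bar b\bar a^{-1}=c'b'c'^{-1}=\xi^{-1}b'w=\xi^{-1}[a,b]\,\bar b,$$
that is, $[\bar a,\bar b]=\xi^{-1}[a,b]$.

Replace $\rho_1(a_g)$ and $\rho_1(b_g)$ by the images of $\bar a$ and $\bar b$ in $G$, and keep the other generators. The result is an action $\rho$ with $[\rho]=[\rho_1]-\xi=x$.

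The elements $w$, $c$ and $c'$ are supported in $V_1\cup\dots\cup V_6\subset U_-$ and preserve each $V_i$. Hence $\rho$ preserves $U$, satisfies $h\rho=\rho_0h$, and agrees with $\rho_1$ on $U_+$. By Lemma \ref{exceptional}, it has an exceptional minimal set. Its kernel lies in $\ker\rho_0$, and every non-trivial element of $\ker\rho_0$ moves a point of $U_+$. So $\rho$ is faithful.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}]
Theorem \ref{main} represents $x$ in genus $\lfloor|e|/2\rfloor+2$. Suppose that $x=[\rho]$ in a smaller genus $g$. The Milnor--Wood inequality, which also gives Euler number zero in genus at most one, forces $g\ge2$ and $|e|=2g-2$. By \cite{Ghys93}, $\rho$ is conjugate in $G$ to a Fuchsian action, and conjugation does not change its class. Conversely, a Fuchsian action with Euler number $e$ has genus $|e|/2+1$.
\end{proof}

\section{Further questions}\label{questions}

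Theorem \ref{sharp} says that the unit tangent bundle of $\Sigma_g$, with either orientation, is the only circle bundle over $\Sigma_g$ that has horizontal foliations but no smooth one with an exceptional minimal set. Our construction spends one handle on the correction, so it gives no information when the base is a sphere with cone points.

\begin{question}
Which Seifert manifolds with base $S^2$ carry a smooth horizontal foliation with an exceptional minimal set?
\end{question}

One can also ask for an approximation theorem in place of an existence theorem. By Theorem \ref{ghys}, the hypothesis in the next question cannot be dropped.

\begin{question}
Is every non-Fuchsian representation $\Gamma_g\to\PSL(2,\R)$ a uniform limit of smooth actions with exceptional minimal sets?
\end{question}

\end{document}
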